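# On the Scheduling of Preemptive Job Shops

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a job shop, every job follows its own route through the machines and may return to a machine many times. No schedule is shorter than the largest machine load $C$ or the largest job length $D$. It is a long-standing open question whether preemption always permits a schedule of length $O(C+D)$. The best earlier bound for $m$ machines is larger by a factor $O(\log m/\log\log m)$.

We reduce this factor to $O(3^{\log^* m})$, which grows more slowly than every fixed iterate of the logarithm. We obtain the linear bound $O(C+D)$ whenever $C$ and $D$ differ by a factor of at least $\log^{(k)}m$, for any fixed $k$. For the remaining, nearly balanced shops we do not prove a constant factor. The schedules are found in expected polynomial time, by pacing each job to a customer of a product-form queueing network.

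**Keywords:** Job shop; Preemptive scheduling; Makespan; Pacing; Product-form network; Approximation algorithm.

## 1 Introduction

Jobs that revisit the same resources are common in semiconductor fabrication, computer systems and communication networks. The job shop is the standard deterministic model of such systems. Its two elementary lower bounds are the *congestion* $C$, the largest total work of a machine, and the *dilation* $D$, the largest total work of a job. Leighton, Maggs and Rao (1994) proved that length $O(C+D)$ is achievable when operations have unit length and no job visits a machine twice.

Our objective is to schedule preemptive shops with arbitrary routes and arbitrary operation lengths. Theorem 1 gives a schedule of length
$$O\big(3^{\log^*\min\{m,\,C+D\}}\,(C+D)\big).$$
Theorem 2 gives, for every $k\ge1$, a schedule of length
$$O\Big(3^k\big(\max\{C,D\}+\min\{C,D\}\log^{(k)}m\big)\Big).$$
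These results rule out a gap of order $\log m/\log\log m$, of order $\log\log m$, or of the order of any fixed iterated logarithm. They do not decide whether the gap is bounded over all shops.

To see the difficulty, consider many disjoint copies of one small shop, and delay every job by an independent random amount. Most copies behave well, but in some copy all jobs collide. The usual remedy is the Lovász local lemma, applied to the work that reaches a machine in a short window. However, a job that keeps returning to one machine can fill much of a window by itself, so this work need not be concentrated.

Our first step resembles the pacing idea of Özkan and Ward (2015). In their fork-join network, a shared server refrains from running ahead of a parallel branch, and the capacity it releases serves the other job class. We pace each job to a customer of a stationary processor-sharing network. This completes any given job in time $O(C+D)$ with probability at least one half. Repeating the experiment until all jobs succeed would cost a logarithmic factor. Two further steps avoid that cost.

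- The jobs that are left over put most machines in light traffic. We spend the spare capacity on many simultaneous virtual copies of these jobs, and later keep one successful copy. This triples the length of the schedule and reduces the failure probability from $\delta$ to roughly $\exp(-\delta^{-c})$, for a constant $c>0$.
- Once failures are rare enough, each job chooses one of several independent schedules. No job's choice may be more than one index ahead of the choice of a job with which it shares a machine. Each machine then has to follow only two schedules.

The rest of the paper is organized as follows. This section ends with a literature review and our notation. Section 2 specifies the model, and Section 3 analyzes the reference network. Section 4 defines the proposed policy and states the main result, which Sections 5 and 6 prove. Section 7 treats unbalanced shops and unit operations, and Section 8 concludes. The appendix covers running times.

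### 1.1 Literature Review

Shmoys, Stein and Wein (1994) gave the first polylogarithmic guarantee for general job shops, and Goldberg, Paterson, Srinivasan and Sweedyk (2001) improved it. For the preemptive problem, Bansal, Kimbrel and Sviridenko (2006) obtained the ratio $O(\log m/\log\log m)$. This is the best earlier guarantee that we know for arbitrary routes.

Without preemption, a nearly logarithmic loss is unavoidable. Feige and Scheideler (2002) constructed shops whose shortest nonpreemptive schedule exceeds $C+D$ by such a factor, and Mastrolilli and Svensson (2011) proved a corresponding hardness result. Feige and Scheideler also obtained preemptive schedules of length $O(C+D\log\log p_{\max})$ when no job revisits a machine, where $p_{\max}$ is the longest operation. Our concern is the case in which revisits are unrestricted.

A similar pacing principle appears in Özkan and Ward (2015), although none of their theorems is used. Processor-sharing networks were used to bound packet delays by Harchol-Balter and Wolfe (1995). Shah, Walton and Zhong (2014) scheduled switches by emulating a product-form network. The one substantial result that we import is the stationary law of such a network, due to Baskett, Chandy, Muntz and Palacios (1975) and Kelly (1979).

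Three other ideas are borrowed, with proofs given here in the form we need. Separating the failures of a random experiment into small components goes back to Beck (1991). Our weight condition on sets of failed jobs is modeled on that of Kotecký and Preiss (1986). The last step adapts the Lipschitz percolation argument of Dirr, Dondl, Grimmett, Holroyd and Scheutzow (2010).

### 1.2 Notation and Terminology

We write $\log z:=\max\{1,\log_2z\}$, and $\log^{(k)}$ for its $k$-fold iterate. Let $\mathrm{tow}(0):=1$ and $\mathrm{tow}(t+1):=2^{\mathrm{tow}(t)}$. Then $\log^*z$ is the least $t\ge0$ with $\mathrm{tow}(t)\ge z$.

A *family* is a collection of pairwise disjoint nonempty sets of jobs. For a function $z\ge0$ on sets and a family $\mathcal G$, put $z(\mathcal G):=\prod_{K\in\mathcal G}z(K)$. Suppose that $\sum_{K\ni j}z(K)\le\delta$ for every job $j$. Then for every set $V$ of jobs,
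$$\sum_{\mathcal G:\ \text{all members meet }V}z(\mathcal G)\ \le\prod_{K\cap V\neq\emptyset}(1+z(K))\ \le\ e^{\delta|V|}.\tag{1}$$

We also use the following estimate, in which $a$ ranges over integers and $v\ge2^{12}$:
$$\sum_{a:\ 2^{a/4}\ge v}2^{a+1}\exp(-2^{a/4}/8)\le4v^{-4}e^{-v/16}.\tag{2}$$
It holds because $e^{-x/8}\le x^{-8}e^{-v/16}$ for all $x\ge v$.

## 2 Model Description

### 2.1 Jobs and Schedules

A shop has $m$ machines and $n$ jobs. A job is a finite sequence of operations, each with a specified machine and a positive integer length. In a *schedule*, a machine processes at most one operation at a time, and an operation is processed only after its predecessor is complete. Operations may be interrupted and resumed finitely many times. Deleting some jobs from a schedule leaves a schedule of the others.

Let $p_{ij}$ be the total length of the operations of job $j$ on machine $i$. Then
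$$C:=\max_i\sum_jp_{ij},\qquad D:=\max_j\sum_ip_{ij}.$$
An *$L$-shop* is a shop with $C,D\le L$. In an $L$-shop we put $w_{ij}:=p_{ij}/L$, so that all row and column sums of $(w_{ij})$ are at most one.

Two distinct jobs are *neighbors* if they use a common machine. Let $\Delta$ be the largest number of neighbors of a job.

### 2.2 The Objective

We minimize the length of a schedule of all jobs, which is at least $\max\{C,D\}$. Two elementary reductions will be useful.

**Lemma 1.** *Suppose that a timetable of length $T$ satisfies all the rules of a schedule, except that a machine may process two operations at once. Then the same jobs have a schedule of length $2T$.*

*Proof.* Divide time into intervals on which the set of operations in process is constant. Replace each interval by two intervals of the same length, and let each machine process one of its operations in each. A job has at most one operation in each original interval, so precedence is preserved. ∎

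**Lemma 2.** *Let $L'\ge D$. By concatenating jobs we can obtain a shop with the same machine loads, job lengths at most $L'$, and $\Delta\le2mC/L'$. Any schedule of the new shop is a schedule of the original one.*

*Proof.* Concatenate two jobs of length at most $L'/2$ for as long as possible. In the end, all jobs but at most one are longer than $L'/2$. The total work is at most $mC$, so there are at most $2mC/L'+1$ jobs. ∎

## 3 The Reference Network

Fix an $L$-shop with $N$ operations, and put $\phi:=8N$. The reference network has a unit-speed processor-sharing station for each machine.

Customers of type $j$ arrive according to independent Poisson processes of rate $\lambda:=1/(8L)$ and follow the route of job $j$. An operation of length $p$ consists of $\phi$ consecutive phases. Their service requirements are independent and exponential with mean $2p/\phi$. Thus type $j$ puts load $\rho_{ij}=w_{ij}/4$ on station $i$, and $\rho_i:=\sum_j\rho_{ij}\le1/4$.

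The numbers of customers in the various phases form a Markov chain. By Baskett et al. (1975), or Chapter 3 of Kelly (1979), its stationary law is as follows.

- The stations are independent.
- Station $i$ holds $\nu$ customers with probability $(1-\rho_i)\rho_i^\nu$.
- Given $\nu$, the phases of these customers are independent, and each phase at station $i$ has probability proportional to its mean requirement. In particular, a customer has type $j$ with probability $\rho_{ij}/\rho_i$.

We start the network in this law.

**Definition 1 (Paced Schedule).** Run the network until time $65L$. Between consecutive events, let each station serve its customers one after another for equal lengths of time. This gives each customer the same service as processor sharing does.

Call a customer *usable* if it arrives after time $0$, leaves by time $65L$, and receives at least $p$ units of service in each operation of length $p$. Every job with a usable customer of its type selects one. An operation of the job is processed whenever that customer is served in the corresponding operation, until it is complete. The job then waits for the customer, even if its next machine is free. Jobs without a usable customer are *left over*.

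This is a schedule of length at most $65L$ of the jobs that are not left over.

**Proposition 1.** *The set $R$ of leftover jobs satisfies $\mathbf P(S\subseteq R)\le2^{-|S|}$ for every set $S$ of jobs.*

*Proof.* Call a customer *full* if it arrives in $(0,64L]$ and its requirement in every operation is at least the length of that operation. The requirement in an operation of length $p$ has mean $2p$ and variance $4p^2/\phi$. By Chebyshev's inequality, it is less than $p$ with probability at most $1/(2N)$. Hence each customer arriving in $(0,64L]$ is full with probability at least $1/2$. The number $A$ of full customers with types in $S$ is therefore Poisson with mean at least $4|S|$, and
$$\mathbf E\,2^{-A}\le e^{-2|S|}.$$

Let $Z$ be the number of customers with types in $S$ that are present at time $64L$, and put $\rho_{iS}:=\sum_{j\in S}\rho_{ij}$. By stationarity,
$$\mathbf E\,2^Z=\prod_i\frac{1-\rho_i}{1-\rho_i-\rho_{iS}}\le\exp\Big(2\sum_i\rho_{iS}\Big)\le e^{|S|/2}.$$

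A full customer that leaves by time $64L$ is usable. Thus $S\subseteq R$ implies $Z\ge A$. By the Cauchy–Schwarz inequality,
$$\mathbf P(Z\ge A)\le\mathbf E\,2^{(Z-A)/2}\le\big(\mathbf E\,2^Z\cdot\mathbf E\,2^{-A}\big)^{1/2}\le e^{-3|S|/4}\le2^{-|S|}.\qquad∎$$

Running $r$ independent paced schedules in succession, each on the jobs still left over, takes time at most $65rL$. It improves the bound to $2^{-r|S|}$.

## 4 Proposed Policy

The bound in Proposition 1 does not retain its form under our improvement step, because jobs may then fail in clusters. We use a weaker condition that does. From now on, $b\ge256$ is a power of two, and
$$\delta_b:=(2b)^{-26},\qquad B:=4b^2,\qquad b':=2^{b/16}.$$

**Definition 2.** A *$(g,b)$-procedure* is a randomized algorithm that takes an $L$-shop and returns a family $\mathcal K$ of *clusters*, together with a schedule of length at most $gL$ of all jobs outside the clusters. For each input there must be a nonrandom weight function $q\ge0$ on nonempty sets of jobs such that
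$$\mathbf P(\mathcal G\subseteq\mathcal K)\le q(\mathcal G)\quad\text{for every family }\mathcal G,\tag{3}$$
$$\sum_{K\ni j}q(K)\,e^{|K|/b}\le\delta_b\quad\text{for every job }j.\tag{4}$$

The weight function is needed only in the analysis. Jobs in clusters are again called left over.

For example, run $235$ paced schedules in succession and make each leftover job a cluster. Take $q=2^{-235}$ on singletons and $q=0$ elsewhere. Since $\delta_{256}=2^{-234}$, this is a $(15275,256)$-procedure. We call it the *basic procedure*.

The improvement step distinguishes between large and small demands on a machine. For a machine $i$ and an integer $a\ge0$, the *class* of order $a$ is
$$Q_{i,a}:=\{j:\ 2^{-a-1}<w_{ij}\le2^{-a}\}.$$
Classes are indexed by the pair $(i,a)$. The row and column sums of $(w_{ij})$ give
$$\sum_a2^{-a}|Q_{i,a}|\le2,\qquad\text{each job lies in at most }2^{a+1}\text{ classes of order }a.\tag{5}$$

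A class $Q$ of order $a$ is *light* if $2^a\ge B^6$. Its *threshold* is
$$\theta(Q):=\frac{|Q|+2^{a/2}}{4B}.$$
Job $j$ is *heavy* on machine $i$ if $w_{ij}>B^{-6}$. Two distinct jobs are *linked* if they are heavy on a common machine. Each job is linked to at most $B^{12}$ others.

**Definition 3 (Amplification).** Given a $(g,b)$-procedure, the amplified procedure acts as follows.

1. Run the given procedure. Call its clusters the *old clusters*.
2. While some light class $Q$ has more than $\theta(Q)$ members in the remaining old clusters, remove all remaining old clusters that meet $Q$. Declare their union a *new cluster*.
3. Join two remaining old clusters if they contain linked jobs. The union of the clusters in a connected component is a *group*. Each group with more than $2B$ jobs becomes a new cluster. The other groups are *small*.
4. Form the *replicated shop*. It has a copy $(j,\beta)$ of each job $j$ in a small group, for $\beta=1,\dots,B$. An operation of $j$ on machine $i$ is assigned in this copy to machine $(i,\beta)$ if $j$ is heavy on $i$, and to machine $(i,0)$ otherwise. Run the given procedure on this shop, with fresh randomness.
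5. A small group $\Gamma$ is *rescued* if, for some $\beta$, none of the jobs $(j,\beta)$ with $j\in\Gamma$ is left over. For each rescued group, keep the copies with one such $\beta$. Each small group that is not rescued becomes a new cluster.

The output consists of the new clusters and a schedule. This is the schedule of Step 1, followed by the schedule of the kept copies, transferred to the real machines by Lemma 1.

**Proposition 2.** *Amplifying a $(g,b)$-procedure gives a $(3g,b')$-procedure.*

The proof is in Section 6. It remains to complete the jobs that even a highly amplified procedure leaves over.

**Definition 4 (Synchronization).** Let $H:=\lceil\log_2(4n)\rceil$. Run a procedure independently $H$ times on the whole shop, obtaining families $\mathcal K_1,\dots,\mathcal K_H$ and their schedules. Form a directed graph on the pairs $(j,h)$, where $1\le h\le H+1$ is the *height*. It has two kinds of arcs:

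- an *up arc* $(j,h)\to(j',h+1)$ whenever $j$ and $j'$, possibly equal, lie in the same cluster of $\mathcal K_h$;
- a *down arc* $(j,h)\to(j',h-1)$ whenever $j$ and $j'$ are neighbors and $h\ge2$.

Let $h(j)$ be the largest $h$ such that $(j,h)$ is reachable from height $1$. The attempt *succeeds* if $h(j)\le H$ for all $j$. In that case each job $j$ follows schedule number $h(j)$, and we apply Lemma 1.

**Proposition 3.** *Suppose that synchronization uses a $(g,b)$-procedure on an $L$-shop with $\Delta\le b$. Then it succeeds with probability at least $1/2$. When it succeeds, it gives a schedule of all jobs of length at most $2gL$.*

The proof is in Section 5. Put $b_0:=256$ and $b_{t+1}:=2^{b_t/16}$.

The **proposed policy** sets $L:=\max\{C,D\}$ and applies Lemma 2 with $L'=L$. It takes the least $t$ with $b_t\ge\Delta$ and amplifies the basic procedure $t$ times. It then repeats synchronization until an attempt succeeds.

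**Theorem 1.** *For every job shop, the proposed policy runs in expected polynomial time and returns a preemptive schedule of length at most*
$$30550\cdot3^{\log^*\min\{m,L\}}\cdot L,\qquad L=\max\{C,D\}.$$

**Corollary 1.** *Preemptive job shop makespan has a randomized $O(3^{\log^*m})$-approximation algorithm. Only its running time, and not its guarantee, is random.*

**Remark 1.** The bound in terms of $L$ does not depend on the numbers of jobs and machines. The bound in terms of $m$ does not depend on the number or lengths of the operations. We have not optimized the constants.

## 5 Proof of Theorem 1

### 5.1 Proof of Proposition 3

Suppose that the attempt succeeds. Job $j$ is in no cluster of $\mathcal K_{h(j)}$, since otherwise an up arc would lead to $(j,h(j)+1)$. Hence schedule number $h(j)$ completes job $j$.

The down arcs give $h(j')\ge h(j)-1$ for neighbors $j$ and $j'$. The jobs that use a given machine are pairwise neighbors, so $h$ takes at most two values on them. That machine therefore processes at most two operations at once, and Lemma 1 gives length at most $2gL$.

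Suppose instead that the attempt fails. Take a shortest path from height $1$ to height $H+1$. Its up arcs from any one height use distinct clusters. Indeed, if two used the same cluster, an up arc would join the tail of the first to the head of the second, and the path could be shortened. If the path has $d$ down arcs, it has $d+H$ up arcs.

We bound the expected number of paths with these properties. There are $n$ starting jobs and at most $2^{2d+H}$ orders of the up and down arcs. A down arc has at most $\Delta$ choices. An up arc from job $j$ is specified by a set $K\ni j$ and the next job in $K$.

The sets specified at one height must form a family, and different heights are independent. By (3), they all occur as clusters with probability at most the product of their weights. By (4),
$$\sum_{K\ni j}q(K)|K|\le b\delta_b.$$
The failure probability is therefore at most
$$n\sum_{d\ge0}2^{2d+H}\Delta^d(b\delta_b)^{d+H}=n(2b\delta_b)^H\sum_{d\ge0}(4b\delta_b\Delta)^d\le2n\,2^{-H}\le\frac12.$$
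Here we used $2b\delta_b\le1/2$ and $4b\delta_b\Delta\le4b^2\delta_b\le1/2$. ∎

### 5.2 The Number of Amplifications

For every power of two $b\ge256$,
$$b'\ge b^2,\qquad b'/32\ge2^{b/32}.\tag{6}$$
By induction, $b_t\ge32\,\mathrm{tow}(t+1)$.

After Lemma 2 we have $\Delta\le2m$. We also have $\Delta\le L^2$, because a job visits at most $L$ machines and each machine serves at most $L$ jobs. With $x:=\min\{m,L\}$, it follows that
$$\Delta\le32\cdot2^x\le b_{\log^*x}.$$
Thus the policy uses $t\le\log^*x$ amplifications.

By Proposition 2, the resulting procedure is a $(15275\cdot3^t,b_t)$-procedure. Proposition 3 gives the claimed length after at most two attempts on average. The appendix bounds the running time of an attempt. This proves Theorem 1, given Proposition 2. ∎

## 6 Proof of Proposition 2

Fix an $L$-shop. Let $q$ be the weight function of the given procedure on this shop, and write $\delta:=\delta_b$. We check the length of the schedule, then construct a weight function satisfying (3), and finally verify (4).

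### 6.1 The Length of the Schedule

We first show that the replicated shop is an $L$-shop. Job lengths are unchanged, and machine $(i,\beta)$ has load at most $L$ for $\beta\ge1$. After Step 2, each light class $Q$ has at most $\theta(Q)$ members in the remaining clusters. By (5), the load of machine $(i,0)$ is at most
$$BL\sum_{a:\,2^a\ge B^6}2^{-a}\theta(Q_{i,a})\le\frac L4\Big(\sum_a2^{-a}|Q_{i,a}|+4B^{-3}\Big)\le L.\tag{7}$$
Step 4 therefore returns a schedule of length at most $gL$.

All remaining jobs that are heavy on machine $i$ are pairwise linked, so they belong to one group. The kept copies thus use only $(i,0)$ and at most one machine $(i,\beta)$ with $\beta\ge1$. Lemma 1 transfers their schedule to the real machines with length at most $2gL$.

Including Step 1, the total length is at most $3gL$. The new clusters are pairwise disjoint, and every job outside them is completed.

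### 6.2 The New Weight Function

We begin with the probability that small groups are not rescued.

**Lemma 3.** *Given the outcome of Step 1, any $r$ specified small groups all fail to be rescued with probability at most $e^{-2br}$.*

*Proof.* Let $V$ be the set of all copies of the jobs in these groups, so that $|V|\le2B^2r$. Let $X$ be the number of jobs of $V$ left over in Step 4, and let $\tilde q$ be the weight function for the replicated shop.

The clusters of that run which meet $V$ form a family of total size at least $X$. Applying (3), and then (1) with $z(K)=\tilde q(K)e^{|K|/b}$, gives
$$\mathbf E\,e^{X/b}\le e^{\delta|V|}.$$

If none of the $r$ groups is rescued, each has a leftover job for every $\beta$, so $X\ge Br$. By Markov's inequality, this has probability at most
$$\exp(2\delta B^2r-Br/b)\le e^{-2br},$$
because $B/b=4b$ and $2\delta B^2\le2b$. ∎

Call a family *connected* if the graph that joins two of its members whenever they contain linked jobs is connected. For a nonempty set $M$ of jobs, define
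$$q_1(M):=\sum_{\substack{Q\text{ light}\\ \theta(Q)<|M|}}\ \sum_{\substack{\mathcal G\text{ partitions }M\\ \text{all members meet }Q}}q(\mathcal G),\qquad q_2(M):=\sum_{\substack{\mathcal G\text{ partitions }M\\ \mathcal G\text{ connected}}}q(\mathcal G).$$
The new weight function is
$$q'(M):=q_1(M)+\eta(|M|)\,q_2(M),\qquad\eta(s):=\begin{cases}e^{-2b},&s\le2B,\\1,&s>2B.\end{cases}$$
It depends only on the shop.

Let $M_1,\dots,M_r$ be pairwise disjoint, and suppose that all are new clusters. Each is a union of old clusters. If $M_\ell$ arises in Step 2, its partition into old clusters is indexed by a term of $q_1(M_\ell)$. If it arises in Step 3 or Step 5, its partition is indexed by a term of $q_2(M_\ell)$.

Fix one such term for each $\ell$. Since the $M_\ell$ are disjoint, the chosen partitions together form a family. By (3), all its members are old clusters with probability at most the product of their weights. Lemma 3 contributes a further factor $e^{-2b}$ for each $M_\ell$ that arises in Step 5.

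Summing over the choices of terms gives
$$\mathbf P(M_1,\dots,M_r\text{ are all new clusters})\le\prod_{\ell=1}^rq'(M_\ell).$$
This is (3) for the amplified procedure.

### 6.3 The Total Weight at a Job

Put $z(K):=q(K)e^{|K|/(2b)}$. By (4), every job $j$ satisfies
$$\sum_{K\ni j}z(K)\,e^{|K|/(2b)}\le\delta,\qquad\sum_{K\ni j}z(K)|K|\le2b\delta.\tag{8}$$
We bound the contributions of $q_1$ and $q_2$ separately.

**Clusters from overloaded classes.** Consider a term of $q_1(M)$ indexed by $Q$ and $\mathcal G$. Since $|M|>\theta(Q)$,
$$q(\mathcal G)\,e^{|M|/(4b)}\le z(\mathcal G)\,e^{-\theta(Q)/(4b)}.$$

Fix $j$. We first choose the member $K\in\mathcal G$ that contains $j$, then the class $Q$, which meets $K$, and then the other members of $\mathcal G$. By (1),
$$\sum_{M\ni j}q_1(M)e^{|M|/(4b)}\le\sum_{K\ni j}z(K)\sum_{\substack{Q\text{ light}\\ Q\cap K\ne\emptyset}}\exp\Big(\delta|Q|-\frac{\theta(Q)}{4b}\Big).$$

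For a light class of order $a$ we have $2^{a/4}\ge8b^3$. Also $\delta\le1/(64b^3)$. Hence
$$\delta|Q|-\frac{\theta(Q)}{4b}=\delta|Q|-\frac{|Q|+2^{a/2}}{64b^3}\le-\frac{2^{a/4}}8.$$
By (5), at most $2^{a+1}|K|$ classes of order $a$ meet $K$. Using (8), and (2) with $v=8b^3$, we obtain
$$\sum_{M\ni j}q_1(M)e^{|M|/(4b)}\le2b\delta\,e^{-b^3/2}.\tag{9}$$

**Clusters from groups.** Let $F_s$ be the maximum over $j$ of $\sum z(\mathcal G)$, where the sum is over connected families that cover $j$ and have at most $s$ members. We prove by induction that $F_s\le\delta$, starting from $F_0=0$.

Take such a family with at most $s+1$ members, and remove the member $K$ that contains $j$. The rest splits into connected families with at most $s$ members each. Each of them covers a job linked to a job of $K$, and different ones cover different such jobs. There are at most $B^{12}|K|$ jobs linked to jobs of $K$. Therefore
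$$F_{s+1}\le\max_j\sum_{K\ni j}z(K)(1+F_s)^{B^{12}|K|}\le\max_j\sum_{K\ni j}z(K)\,e^{\delta B^{12}|K|}\le\delta.$$
The last inequality follows from (8) and $\delta B^{12}=(2b)^{-2}\le1/(2b)$.

Thus $\sum_{M\ni j}q_2(M)e^{|M|/(2b)}\le\delta$. Since $2B/(4b)=2b$, we have $\eta(s)e^{-s/(4b)}\le e^{-2b}$ for every $s$. It follows that
$$\sum_{M\ni j}\eta(|M|)\,q_2(M)\,e^{|M|/(4b)}\le\delta e^{-2b}.\tag{10}$$

Adding (9) and (10), and using $b'\ge4b$, gives
$$\sum_{M\ni j}q'(M)e^{|M|/b'}\le e^{-2b}\le(2b')^{-26}=\delta_{b'}.$$
The second inequality holds because $26(1+b/16)\ln2\le2b$ for $b\ge256$. This is (4), and Proposition 2 is proved. ∎

## 7 Extensions

Section 7.1 shows that few amplifications are needed when $C$ and $D$ differ. Section 7.2 treats shops with unit operations and no preemption.

### 7.1 Unbalanced Shops

**Theorem 2.** *There is an absolute constant $c$ such that, for every integer $k\ge1$ and every job shop, a preemptive schedule of length at most*
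$$c\,3^k\big(\max\{C,D\}+\min\{C,D\}\log^{(k)}m\big)$$
*can be found in expected polynomial time.*

In particular, for fixed $k$ the length is $O(C+D)$ whenever $\max\{C/D,D/C\}\ge\log^{(k)}m$.

*Proof.* Let $y$ be the least power of two with $y\ge2^{12}\log^{(k+1)}m$. Then $y^4=O(\log^{(k)}m)$. In this proof we start the sequence $(b_t)$ from $b_0:=2^{y/512}$. We have $b_0\ge y/16\ge256$ and $\delta_{b_0}\ge2^{-y/16}$.

Call an $L$-shop *lightly loaded* if $C\le L/y$, and *short* if $D\le L/y^4$. If $C\le D$, the given shop is lightly loaded for $L=\max\{D,yC\}$. Otherwise it is short for $L=\max\{C,y^4D\}$.

For $b\ge b_0$, both properties pass to the replicated shop. This is immediate for short shops. For lightly loaded shops, the bound (7) improves to $(L/4)(2/y+4B^{-3})\le L/y$. The proofs of Propositions 2 and 3 therefore apply to procedures that are defined only on shops of one of these two kinds. We construct an $(O(1),b_0)$-procedure for each kind.

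*Lightly loaded shops.* Make $y$ copies of every job, all on the original machines. The result is an $L$-shop, and we run one paced schedule on it. Keep one completed copy of each job that has one, and make every other job a singleton cluster. Proposition 1 gives (3) with weight $2^{-y}$ on singletons. Condition (4) holds because $e\,2^{-y}\le2^{-y/16}$.

*Short shops.* Every nonempty class has order $a$ with $2^a\ge y^4$. We use rounds $u=1,\dots,\log_2y$. At the start of round $u$, the remaining jobs form a $(2^{1-u}L)$-shop. Run six paced schedules on this shop in succession. Then, while some class $Q$ of the original shop has more than
$$\theta_u(Q):=2^{-u}\,\frac{|Q|+2^{a/2}}4$$
remaining members, remove those members and declare them a cluster.

By (5), all machine loads are now at most $2^{-u}L$, as the next round requires. After the last round the remaining jobs form a lightly loaded $L$-shop, to which we apply the preceding procedure. The total length is at most $780L+65L$.

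All jobs of a cluster removed in round $u$ were left over in $6u$ paced schedules. Applying Proposition 1 conditionally to each run gives (3) with
$$q(K):=2^{-y}\,\mathbf 1\{|K|=1\}+\sum_u\ \sum_{Q\supseteq K:\ \theta_u(Q)<|K|}2^{-6u|K|}.$$

For fixed $u$ and $Q$, we use $e^22^{-6u}\le2^{-u}/4$ and $2^u\le2^{a/4}$ to get
$$\sum_{K\subseteq Q:\ |K|>\theta_u(Q)}(e\,2^{-6u})^{|K|}\le e^{-\theta_u(Q)}(1+e^22^{-6u})^{|Q|}\le\exp(-2^{a/4}/4).$$
By (5), and (2) with $v=y$,
$$\sum_{K\ni j}q(K)e^{|K|}\le e\,2^{-y}+4y^{-4}(\log_2y)\,e^{-y/16}\le2^{-y/16}.$$
This implies (4).

*Completing the schedule.* Before running these procedures, apply Lemma 2, with $L'=L$ in the lightly loaded case and $L'=L/y^4$ in the short case. The shop keeps its kind, and $\Delta\le2my^4$.

Since $b_0/32\ge\log^{(k)}m$, (6) gives $b_k\ge32m$. Also $b_1\ge b_0^2\ge16y$, so $b_2\ge2^y\ge y^4$. Hence
$$b_{k+2}\ge b_{k+1}^2\ge32my^4\ge\Delta.$$
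The least $t$ with $b_t\ge\Delta$ is thus at most $k+2$. Propositions 2 and 3 give a schedule of length $O(3^kL)$. ∎

### 7.2 Unit Operations without Preemption

**Corollary 2.** *If all operations have unit length, Theorems 1 and 2 hold without preemption, with their bounds multiplied by three.*

*Proof.* In a preemptive schedule, let an operation start at time $s$ and finish at time $f\ge s+1$. Give it the window $[\lceil3s\rceil,\lfloor3f\rfloor]$, which contains an integer time slot. The windows of a job occur in order and do not overlap.

Consider the operations of one machine whose windows lie in an integer interval $[u,v]$ with $v>u$. They were originally processed within $[(u-1)/3,(v+1)/3]$. Their number is therefore at most $(v-u+2)/3\le v-u$. By Hall's theorem, each machine can assign its operations to distinct slots in their windows. A bipartite matching algorithm finds the assignment. ∎

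## 8 Concluding Remarks

With preemption, the shortest schedule of any job shop is within a factor $O(3^{\log^*m})$ of the elementary lower bound. The factor is constant once congestion and dilation are separated by any fixed iterated logarithm. The nearly logarithmic gap of the nonpreemptive problem thus does not carry over, even when jobs revisit machines arbitrarily often.

Whether $O(C+D)$ holds for every shop remains open. Our only unbounded loss is the factor three in Proposition 2. One part pays for the first run, and two parts pay for the leftover jobs, however rare they are. An amplification step that lost only a factor $1+O(b^{-\gamma})$, for some $\gamma>0$, would give the linear bound in full.

## Appendix: Running Time

**A paced schedule.** The initial law and the transition rates of the reference network are rational. Its initial state and its sequence of transitions, including the identities of the customers, can therefore be sampled exactly in expected polynomial time per step. Given this sequence, the holding times are independent and exponential.

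Sample the $\ell$th holding time to finite precision and round it up, with error at most $2^{-\ell}L$. Stop when the rounded clock reaches $65L$, and apply Definition 1 to the rounded trajectory.

Every event that truly occurs by time $64L$ occurs by time $65L$ on the rounded clock. Rounding only increases the service that a customer receives in each operation. A full customer that truly leaves by time $64L$ is therefore still usable, and the proof of Proposition 1 is unchanged.

Each customer causes at most $\phi N+1$ events. The number of customers involved is a sum of at most $N$ geometric variables with mean at most $1/3$ and a Poisson variable with mean at most $9n$. All its fixed moments are polynomial in $N$. The expected bit complexity is thus polynomial in the input size.

**The recursion.** If $t\ge1$ amplifications are used, then $b_{t-1}<\Delta\le n$. By (6),
$$\prod_{u<t}b_u\le b_{t-1}^2\le n^2.$$
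Every shop in the recursion therefore has at most $4^tn^4$ times as many operations as the original one. There are $2^t$ calls to the initial procedure, and $t\le\log^*n$. Theorem 2 adds only factors polynomial in $y=O(\log m)$.

Store a schedule as a list of time intervals, each with a fixed assignment of operations to machines. Concatenating or superimposing schedules adds their numbers of breakpoints, and Lemma 1 doubles that number. The times are obtained by addition, subtraction and doubling from the rational times of polynomially many paced schedules. Forming classes, groups and heights takes polynomial time. Each synchronization attempt therefore runs in expected polynomial time.
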